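\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}
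\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vcd}{vcd}

\begin{document}

\title[A Topological Criterion for Completeness]{A Topological Criterion for the Completeness of Compact Manifolds Modelled on Reductive Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a topological criterion for the completeness of a compact manifold
locally modelled on a reductive homogeneous space $G/H$. If $G/H$ has finite
fundamental group, then completeness depends only on the homotopy type of the
manifold. For arbitrary $G/H$, the manifold is complete as soon as the virtual
cohomological dimension of its holonomy group does not exceed the non-compact
dimension of $G/H$. In particular, a compact pseudo-Riemannian manifold of
signature $(p,q)$, $q\geq 2$, and constant negative curvature is geodesically
complete if and only if its fundamental group has virtual cohomological
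dimension at most $p$. The developing map is not assumed to be injective, and
the holonomy group is not assumed to be discrete.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A manifold locally modelled on a homogeneous space $X=G/H$ is complete if its
developing map is a covering of $X$. We consider the case where $G$ and $H$ are
reductive. It includes the semisimple symmetric spaces, and among them the
pseudo-Riemannian spaces of constant non-zero curvature. If $H$ is not compact,
it is a long-standing question whether compact manifolds modelled on $X$ are
complete, see \cite{Tholozan,MO}. In Lorentzian signature the answer is
affirmative for constant curvature, by Carri\`ere \cite{Carriere} and Klingler
\cite{Klingler}, and this was extended to locally symmetric spaces in
\cite{AH}. In higher signature, Tholozan \cite{Tholozan} proved completeness
for quotients of open subsets of a simple Lie group of rank one. Related
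results for quotients of open subsets of affine space appear in
\cite{DGH1,DGH2}.

The question arises even for a manifold which is already known to carry one
complete structure: can it carry another one which is incomplete? For compact
quotients of $\SL(2,\CC)$, Ghys \cite{Ghys} showed that the structures close to
the standard one are complete, and Tholozan \cite{Tholozan} extended this to
their connected component in the deformation space. Kassel and Tholozan
\cite{KT} treated small deformations for many other spaces. None of these
results applies to a structure which cannot be deformed to a complete one.

We settle this second question for all reductive homogeneous spaces with finite
fundamental group. Completeness turns out to be a homotopy invariant
(Theorem \ref{thm_homotopy}). On a given compact manifold, therefore, either
all structures modelled on $X$ are complete or none is. For arbitrary reductive
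$X$, we prove that the holonomy group of an incomplete compact manifold has
virtual cohomological dimension strictly larger than the non-compact dimension
of $X$ (Theorem \ref{thm_vcd}). This is a converse to the dimension formula of
Kulkarni and Kobayashi for compact quotients. It is also a counterpart of the
theorem of Goldman and Hirsch \cite[Theorem 3.5]{GH} on affine manifolds with
solvable holonomy of small rank, but it needs no solvability.

Both results follow from a structure theorem which holds for every compact
manifold $M$ modelled on $X$. The part of the universal cover of $M$ which
develops into a maximal compact orbit $Y\subset X$ is a Riemannian manifold $F$.
We show that $F$ carries the whole homotopy type of the universal cover, and
that $M$ is complete if and only if $F$ is.

We do not decide whether incomplete compact manifolds modelled on $X$ exist.

\section{Preliminaries}

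Throughout, $H\subset G$ are subgroups of $\GL(m,\RR)$. Each has finite index
in a real algebraic group and is stable under transposition. Let $\frg$ and
$\frh$ be their Lie algebras. We put
\[
K=G\cap\OO(m),\qquad L=H\cap K,
\]
and write $\frg=\frk\oplus\frp$ for the splitting into skew-symmetric and
symmetric matrices. By the Cartan decomposition, $H/L$ is contractible. The
norm $|\xi|^2=\tr(\xi\xi^\top)$ on $\frg$ is invariant under $\Ad(K)$, and the
quadratic form
\begin{equation}\label{eq_trace}
\tr(\xi^2)=|\xi_\frp|^2-|\xi_\frk|^2
\end{equation}
is invariant under $\Ad(G)$.

The \emph{reductive homogeneous space} $X=G/H$ is assumed to be connected. Let
$Y=K/L\subset X$ be the $K$-orbit of the base point, and put
\[
n=\dim X,\qquad d=\dim Y,\qquad r=n-d .
\]
The number $r$ is the \emph{non-compact dimension} of $X$. The form
\eqref{eq_trace} induces a $G$-invariant pseudo-Riemannian metric of signature
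$(r,d)$ on $X$, which is negative definite on $Y$. We regard $Y$ as a
Riemannian manifold by reversing the sign.

We shall use two known facts. For the first see \cite[Lemma 2.7]{Kobayashi},
and for the second see \cite{Kulkarni} and \cite[Corollary 5.5]{Kobayashi}.

\begin{lem}\label{lem_bundle}
$X$ is diffeomorphic to a vector bundle of rank $r$ with zero section $Y$.
In particular, the inclusion $Y\subset X$ is a homotopy equivalence.
\end{lem}

\begin{thm}\label{thm_kobayashi}
If a subgroup $\Gamma\subset G$ acts properly discontinuously and cocompactly
on $X$, then $\vcd\Gamma=r$.
\end{thm}

Here $\vcd$ denotes virtual cohomological dimension. It is taken to be infinite
for groups which are not virtually torsion-free.

From now on, $M$ is a compact connected manifold without boundary, with
universal cover $\wt M$.

\begin{definition}
A \emph{$(G,X)$-structure} on $M$ is given by a homomorphism
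$\hol:\pi_1(M)\to G$ and a $\hol$-equivariant local diffeomorphism
$\dev:\wt M\to X$. Its \emph{holonomy group} is $\Gamma=\hol(\pi_1(M))$.
The structure is \emph{complete} if $\dev$ is a covering map.
\end{definition}

The geodesics of $X$ are the curves $g\exp(t\xi)H$ with $\xi\perp\frh$, so $X$
is geodesically complete. Hence a $(G,X)$-structure is complete if and only if
the induced metric on $M$ is geodesically complete
\cite[Corollary 7.29]{ONeill}.

Let $N$ be a normal subgroup of $\pi_1(M)$ which is contained in $\ker\hol$.
We write
\[
M_N=\wt M/N,\qquad Q=\pi_1(M)/N .
\]
The developing map descends to a $Q$-equivariant map $D_N:M_N\to X$, and
\[
F_N=D_N^{-1}(Y)
\]
is a properly embedded submanifold of dimension $d$. We give $F_N$ the
Riemannian metric pulled back from $Y$. For trivial $N$ we simply write $F$.
All homology groups of spaces have coefficients in $\ZZ/2$.

In section \ref{sec_structure} we prove that $F_N$ is homotopy equivalent to
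$M_N$ and that $F$ detects completeness. The homotopy invariance of
completeness is deduced in section \ref{sec_homotopy}, and the bound for
holonomy groups in section \ref{sec_dimension}. Section \ref{sec_examples}
applies these results to spaces of constant curvature and to group manifolds.
A standard lemma on lifting paths, which is needed in section
\ref{sec_structure}, is proved in section \ref{sec_lifting}.

\section{Structure Theorem}
\label{sec_structure}

Fix a $(G,X)$-structure on $M$ and a subgroup $N$ as above. Pulling back the
bundle $G\to X$ gives a principal $H$-bundle
\[
P=\{(x,g)\in M_N\times G \mid D_N(x)=gH\}
\]
over $M_N$. The projection $\delta:P\to G$ is a local diffeomorphism. The group
$Q$ acts on $P$ by $\gamma(x,g)=(\gamma x,\hol(\gamma)g)$, and this commutes
with the right action of $H$.

Let $S=K\backslash G$, with base point $s_0=K$. We give $G$ the
\emph{right}-invariant metric defined by $|\cdot|$, and $S$ the quotient
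metric. Thus, for $\zeta\in\frg$, the curve $\exp(t\zeta)g$ in $G$ has initial
speed $|\zeta|$, and its image in $S$ has initial speed $|\zeta_\frp|$. The
space $S$ is a simply connected symmetric space of non-positive curvature, on
which $G$ acts isometrically from the right. We study the $H$-equivariant
submersion
\[
f:P\to S,\qquad f(z)=K\delta(z).
\]
In general $f$ has no equivariance with respect to $Q$. Nevertheless, the
compactness of $M$ gives uniform control over it.

\begin{lem}\label{lem_connection}
There exist a complete Riemannian metric $\|\cdot\|$ on $P$ and a smooth
subbundle $\cE\subset TP$ complementary to $\ker df$, both invariant under $H$,
such that
\begin{equation}\label{eq_bounds}
\|v\|\leq|df(v)|\quad\text{and}\quad|d\delta(v)|\leq\sqrt2\,|df(v)|
\qquad\text{for all }v\in\cE .
\end{equation}
\end{lem}
\begin{proof}
As $H/L$ is contractible, the principal $H$-bundle $Q\backslash P\to M$ has a
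smooth reduction to $L$. Let $R\subset P$ be its preimage. Then $R$ is
invariant under $Q$ and $L$, the quotient $Q\backslash R$ is compact, and
$P=R\times_L H$.

For $z\in R$ and $v\in T_zP$, put $\xi(v)=\delta(z)^{-1}d\delta(v)\in\frg$, and
define
\[
\|v\|=|\xi(v)|,\qquad \cE_z=\{v\in T_zP\mid \xi(v)\in\frp\}.
\]
Both are invariant under $Q$, because $\xi$ is. They are invariant under $L$,
because $\Ad(L)$ preserves $|\cdot|$ and $\frp$. They therefore extend uniquely
to a smooth $H$-invariant metric and a smooth $H$-invariant subbundle on all of
$P$. The group $Q\times H$ acts by isometries, and a compact subset of $P$
meets all of its orbits. So there is a fixed positive radius for which all
closed balls are compact, and the metric is complete.

All terms in \eqref{eq_bounds} are invariant under $H$, so it is enough to
consider $v\in\cE_z$ with $z\in R$. Put $\xi=\xi(v)$ and
$\zeta=\Ad(\delta(z))\xi$. Then $d\delta(v)=\zeta\,\delta(z)$, and hence
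\[
|d\delta(v)|=|\zeta|,\qquad |df(v)|=|\zeta_\frp| .
\]
Since $\xi\in\frp$, the invariance of \eqref{eq_trace} gives
\[
\|v\|^2=\tr(\xi^2)=\tr(\zeta^2)=|\zeta_\frp|^2-|\zeta_\frk|^2 .
\]
It follows that $\|v\|\leq|\zeta_\frp|$ and $|\zeta_\frk|\leq|\zeta_\frp|$,
which proves \eqref{eq_bounds}. In particular, $df$ is injective on $\cE$. The
rank of $\cE$ is $\dim\frp=\dim S$, so $\cE$ is complementary to $\ker df$.
\end{proof}

\begin{remark}
The last estimate is the one by which a complete spacelike submanifold is seen
to be a graph, as in \cite{Mess}. Here it is applied to a distribution which
need not be integrable. For compact quotients of $X$ itself, a uniform descent
towards $Y$ also occurs in the proof of the sharpness theorem of \cite{KT}.
\end{remark}

Put $P_0=f^{-1}(s_0)=\delta^{-1}(K)$. By Lemma \ref{lem_connection} and
Proposition \ref{prop_lifting}, there is a diffeomorphism
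\begin{equation}\label{eq_Phi}
\Phi:P_0\times T_{s_0}S\to P .
\end{equation}
The path $t\mapsto\Phi(z,t\eta)$ is the lift of the geodesic
$t\mapsto\exp_{s_0}(t\eta)$ which starts at $z$ and is tangent to $\cE$.

\begin{thm}\label{thm_structure}
The inclusion $F_N\subset M_N$ is a homotopy equivalence. In particular, $F_N$
is non-empty and connected.
\end{thm}
\begin{proof}
The group $L$ preserves $\cE$, and it acts on $S$ by isometries which fix
$s_0$. So $\Phi$ is $L$-equivariant. The deformation
$\Phi(z,\eta)\mapsto\Phi(z,t\eta)$, $0\leq t\leq1$, therefore descends to a
deformation retraction of $P/L$ onto $P_0/L$.

The projection $P/L\to M_N$ is a fibre bundle with contractible fibre $H/L$, so
it is a homotopy equivalence as well. It maps $P_0/L$ diffeomorphically onto
$F_N$. Indeed, a point $x$ lies in $F_N$ exactly if $D_N(x)=kH$ for some
$k\in K$, and $k$ is unique up to right multiplication by $K\cap H=L$.
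\end{proof}

\begin{thm}\label{thm_complete}
The $(G,X)$-structure on $M$ is complete if and only if the Riemannian manifold
$F$ is complete.
\end{thm}
\begin{proof}
If $\dev$ is a covering, then $F$ is a Riemannian covering of the compact
manifold $Y$, so it is complete.

Conversely, assume that $F$ is complete, and take $N$ to be trivial. Lift
$\dev$ to a map $\wt D:\wt M\to\wt X$ into the universal cover of $X$. By Lemma
\ref{lem_bundle}, the preimage $\wt Y$ of $Y$ in $\wt X$ is connected and
simply connected. By Theorem \ref{thm_structure}, $F$ is non-empty and
connected. The local isometry $\wt D:F\to\wt Y$ is a covering, since $F$ is
complete, and so it is a diffeomorphism.

Let $G'$ be the fibre product of $\wt X$ and $G$ over $X$. This is a covering
space of $G$, and the metric pulled back from $G$ is complete. The map $\delta$
lifts to
\[
\delta':P\to G',\qquad \delta'(x,g)=(\wt D(x),g).
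\]
By the previous paragraph, $\delta'$ maps $P_0$ homeomorphically onto the
preimage of $K$ in $G'$, which is closed. Hence the restriction of $\delta'$ to
$P_0$ is proper.

We claim that $\delta'$ is proper. Let $C\subset G'$ be compact. Its image in
$S$ lies within some distance $\ell$ of $s_0$. So every point of
$\delta'^{-1}(C)$ has the form $\Phi(z,\eta)$ with $|\eta|\leq\ell$. By the
second inequality in \eqref{eq_bounds}, the path $\delta'(\Phi(z,t\eta))$,
$0\leq t\leq1$, has length at most $\sqrt2\,\ell$. Thus $\delta'(z)$ lies in
the closed $\sqrt2\,\ell$-neighbourhood of $C$, which is compact. This confines
$z$ to a compact subset of $P_0$. The closed set $\delta'^{-1}(C)$ is therefore
contained in a compact set, which proves the claim.

Every compact subset of $\wt X$ is contained in the image of a compact subset
$C$ of $G'$. Its preimage under $\wt D$ is then contained in the projection of
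$\delta'^{-1}(C)$ to $\wt M$. So $\wt D$ is a proper local diffeomorphism, and
hence a covering. As $\wt X$ is simply connected, $\wt D$ is a diffeomorphism.
\end{proof}

\begin{cor}\label{cor_alternative}
Exactly one of the following holds:
\begin{enumerate}
\item
$F_N$ is compact, $\Ho_d(M_N)\neq0$, and $D_N:M_N\to X$ is a finite covering.
In this case $M$ is complete, and $Q$ acts properly discontinuously and
cocompactly on $X$.
\item
$F_N$ is not compact, and $\Ho_j(M_N)=0$ for all $j\geq d$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{thm_structure}, $M_N$ has the homology of the connected
$d$-manifold $F_N$. This gives the statements on homology.

If $F_N$ is compact, then its Riemannian covering $F$ is complete. By Theorem
\ref{thm_complete}, $D_N$ is a covering. It is finite, because its restriction
$F_N\to Y$ is. The group $Q$ acts properly discontinuously and cocompactly on
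$M_N$, and $D_N$ is equivariant, proper and surjective. So the action of $Q$ on
$X$ has the same properties.
\end{proof}

\section{Homotopy Invariance of Completeness}
\label{sec_homotopy}

\begin{thm}\label{thm_homotopy}
Assume that $\pi_1(X)$ is finite. A $(G,X)$-structure on a compact manifold $M$
is complete if and only if
\[
\Ho_d(\wt M)\neq0 .
\]
Consequently, if $M$ carries a complete $(G,X)$-structure, then every
$(G,X)$-structure on every compact manifold homotopy equivalent to $M$ is
complete.
\end{thm}
\begin{proof}
If the structure is complete, then $\wt M$ is diffeomorphic to $\wt X$. By
Lemma \ref{lem_bundle}, it is homotopy equivalent to $\wt Y$, which is a
compact $d$-manifold since $\pi_1(X)$ is finite. So $\Ho_d(\wt M)\neq0$. The
converse is Corollary \ref{cor_alternative} with trivial $N$. Finally, a
homotopy equivalence lifts to a homotopy equivalence of the universal covers.
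\end{proof}

The homological condition can often be verified without knowing any complete
structure. In the next statement, the fibration need not be related to the
geometry in any way.

\begin{cor}\label{cor_fibration}
Let $M\to B$ be a smooth fibre bundle whose fibre $E$ is connected, has finite
fundamental group, and has dimension at least $d$. Then every $(G,X)$-structure
on $M$ is complete.
\end{cor}
\begin{proof}
The induced map $\wt M\to\wt B$ is a fibre bundle whose fibre $E'$ is a
connected finite cover of $E$. Let $e=\dim E$, and let $i$ be maximal with
$\Ho_i(\wt B)\neq0$. In the Serre spectral sequence, the term
\[
E^2_{i,e}=\Ho_i(\wt B)\otimes\Ho_e(E')
\]
is non-zero, and all differentials into it and out of it vanish. So
$\Ho_{i+e}(\wt M)\neq0$, with $i+e\geq d$. This excludes case (2) of Corollary
\ref{cor_alternative}.
\end{proof}

When $\pi_1(X)$ is infinite, we obtain the following weaker form of Theorem
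\ref{thm_homotopy}.

\begin{prop}\label{prop_infinite}
Let $\Gamma_0\subset G$ act freely, properly discontinuously and cocompactly on
$X$. Every $(G,X)$-structure on $\Gamma_0\backslash X$ whose holonomy is trivial
on the subgroup $\pi_1(X)$ is complete, and its holonomy group acts properly
discontinuously and cocompactly on $X$.
\end{prop}
\begin{proof}
Take $N=\pi_1(X)$. Then $M_N$ is diffeomorphic to $X$, and $\Ho_d(X)\neq0$ by
Lemma \ref{lem_bundle}. Now apply Corollary \ref{cor_alternative}.
\end{proof}

\section{Dimension Bounds for Holonomy Groups}
\label{sec_dimension}

In this section there is no assumption on $\pi_1(X)$.

\begin{lem}\label{lem_vcd}
If $\vcd Q\leq r$, then case \textup{(1)} of Corollary \ref{cor_alternative}
holds.
\end{lem}
\begin{proof}
Let $Q'\subset Q$ be a subgroup of finite index and of cohomological dimension
at most $r$. Then $M'=Q'\backslash M_N$ is a compact $n$-manifold, so
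$\Ho_n(M')\neq0$. Consider the spectral sequence of the covering,
\[
E^2_{i,j}=\Ho_i\bigl(Q',\Ho_j(M_N)\bigr)\ \Longrightarrow\ \Ho_{i+j}(M').
\]
Its terms vanish for $i>r$. Hence $\Ho_j(M_N)\neq0$ for some $j\geq n-r=d$.
\end{proof}

\begin{thm}\label{thm_vcd}
Let $M$ be a compact manifold with a $(G,X)$-structure and holonomy group
$\Gamma$. Let $\widehat M=\wt M/\ker\hol$ be its holonomy cover. The following
are equivalent:
\begin{enumerate}
\item
The developing map $\widehat M\to X$ is a finite covering.
\item
$\Gamma$ acts properly discontinuously and cocompactly on $X$.
\item
$\vcd\Gamma\leq r$.
\item
$\Ho_d(\widehat M)\neq0$.
\end{enumerate}
If $M$ is incomplete, then $\vcd\Gamma\geq r+1$ and $\vcd\pi_1(M)\geq r+1$.
\end{thm}
\begin{proof}
Take $N=\ker\hol$. Each of (1) and (4) is equivalent to the compactness of
$F_N$ and implies (2), by Corollary \ref{cor_alternative}. Theorem
\ref{thm_kobayashi} shows that (2) implies (3), and Lemma \ref{lem_vcd} shows
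that (3) implies (1). The bound for $\pi_1(M)$ is Lemma \ref{lem_vcd} with
trivial $N$.
\end{proof}

Condition (3) refers to $\Gamma$ as an abstract group. Combining it with
superrigidity, we get a rigidity theorem in which completeness is part of the
conclusion.

Let $G_0$ be the group of real points of a simply connected almost simple real
algebraic group. Assume that $G_0$ has real rank at least two, or is
$\Sp(k,1)$ with $k\geq2$, or is $\mathrm{F}_4^{-20}$. We use the superrigidity
theorems of Margulis \cite{Margulis} and Corlette \cite{Corlette} in the
following form, see \cite{FH}. On a subgroup of finite index, every linear
representation of a uniform lattice in $G_0$ is a product $\varphi\kappa$.
Here $\varphi$ is a continuous representation of $G_0$, and $\kappa$ is a
homomorphism with relatively compact image which centralizes $\varphi(G_0)$.
The group $\varphi(G_0)$ lies in the Zariski closure of the image of the
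lattice.

\begin{cor}\label{cor_rigid}
Assume that the holonomy of $M$ factors through a quotient $Q$ of $\pi_1(M)$
which is isomorphic to a uniform lattice in $G_0$, and that the symmetric space
of $G_0$ has dimension at most $r$. Then $M$ is complete. Moreover, a subgroup
of finite index in $\Gamma$ is a uniform lattice in a closed reductive subgroup
of $G$ which acts properly on $X$.
\end{cor}
\begin{proof}
We have $\vcd Q\leq r$. By Lemma \ref{lem_vcd}, $M$ is complete and $\Gamma$
acts properly discontinuously on $X$. Write $\hol=\varphi\kappa$ on a subgroup
$Q'$ of finite index in $Q$. The connected group $\varphi(G_0)$ lies in $G$,
and hence so does the compact closure $C$ of $\kappa(Q')$. The group
$J=\varphi(G_0)C$ is closed and reductive. Since $Q'$ is cocompact in $G_0$,
the discrete group $\hol(Q')$ is cocompact in $J$. As $\hol(Q')$ acts properly
on $X$, so does $J$.
\end{proof}

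\section{Examples}
\label{sec_examples}

\begin{example}\label{ex_spaceform}
Let $\RR^{p,q+1}$ carry a scalar product with $p\geq1$ positive and
$q+1\geq2$ negative squares, and let
\[
X=\{x\in\RR^{p,q+1}\mid\langle x,x\rangle=-1\}=\OO(p,q+1)/\OO(p,q).
\]
The manifolds modelled on $X$ are the pseudo-Riemannian manifolds of signature
$(p,q)$ and constant curvature $-1$. Up to scaling and a change of sign of the
metric, this covers all indefinite metrics of constant non-zero curvature. Here
$Y$ is the sphere $S^q$, so that $d=q$ and $r=p$. For $q=1$, all compact
manifolds modelled on $X$ are complete by \cite{Klingler}. For $q\geq2$, the
space $X$ is simply connected.
\end{example}

\begin{cor}\label{cor_spaceform}
Let $M$ be a compact pseudo-Riemannian manifold of signature $(p,q)$, $q\geq2$,
and constant curvature $-1$. The following are equivalent:
\begin{enumerate}
\item
$M$ is geodesically complete.
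\item
$\Ho_q(\wt M)\neq0$.
\item
$\vcd\pi_1(M)\leq p$.
\item
There is a totally geodesic immersion into $M$ of a connected $q$-manifold
whose induced metric is negative definite and complete.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{thm_homotopy} gives the equivalence of (1) and (2). If $M$ is
complete, then $\wt M=X$. In this case (3) holds by Theorem
\ref{thm_kobayashi}, and the projection of $Y$ gives (4). By Theorem
\ref{thm_vcd}, (3) implies (1).

Let $Z\to M$ be an immersion as in (4). Its universal cover $\wt Z$ develops
into the intersection of $X$ with a negative definite subspace of dimension
$q+1$. After composing $\dev$ with an element of $G$, we may assume that this
intersection is $Y$. We get a local isometry $\wt Z\to F$. Since $\wt Z$ is
complete and $F$ is connected, it is a covering, and $F$ is complete. So (1)
follows from Theorem \ref{thm_complete}.
\end{proof}

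The known obstructions to compact quotients now apply to metrics which are not
assumed to be complete.

\begin{cor}
Let $M$ be an $S^q$-bundle over a compact $p$-manifold, with $p\geq1$ and
$q\geq2$. Every metric of signature $(p,q)$ and constant curvature $-1$ on $M$
is complete. No such metric exists if $p$ is not divisible by
$2^{\lfloor q/2\rfloor}$, or if $(p,q)=(4,2)$.
\end{cor}
\begin{proof}
The first statement is Corollary \ref{cor_fibration}. In the cases listed, $X$
has no compact quotient, by \cite{KMT} and \cite[Theorem A]{LR} respectively.
\end{proof}

For $q=2$, the structure theorem determines the homotopy type of $\wt M$ in the
incomplete case too.

\begin{cor}
An incomplete compact manifold $M$ of signature $(p,2)$ and constant curvature
$-1$ is aspherical. If $n=p+2$ is even, then $(-1)^{n/2}\chi(M)<0$.
\end{cor}
\begin{proof}
By Theorem \ref{thm_structure} and Corollary \ref{cor_alternative}, $F$ is a
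simply connected non-compact surface. So $F$ and $\wt M$ are contractible. For
constant curvature $c$ and signature $(p,q)$ with $p$ and $q$ even, the
Gauss--Bonnet formula \cite{Chern} expresses $\chi(M)$ as a positive multiple
of $(-1)^{q/2}c^{n/2}\,\mathrm{vol}(M)$. Now put $q=2$ and $c=-1$.
\end{proof}

Such a manifold of even dimension would thus have the sign opposite to the one
conjectured by Hopf and Thurston for aspherical manifolds.

\begin{example}
Let $G_1$ be a connected linear semisimple Lie group, and let
$X=(G_1\times G_1)/G_1$ be this group with its biinvariant metric. Then $Y$ is
a maximal compact subgroup of $G_1$, and $r$ is the dimension of the Riemannian
symmetric space of $G_1$. Assume that $\pi_1(G_1)$ is finite. This is the case
for $\SL(k,\RR)$ with $k\geq3$, for $\Sp(k,l)$, and for all complex semisimple
groups. Let $\Gamma_0$ be a uniform lattice in $G_1$. By Theorem
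\ref{thm_homotopy}, every $(G_1\times G_1,X)$-structure on a compact manifold
homotopy equivalent to $\Gamma_0\backslash G_1$ is complete.
\end{example}

The last two examples concern the hypotheses and the limits of the method.

\begin{example}
Compactness of $M$ is essential. If $n\geq2$ and $r\geq1$, remove from $X$ a
point outside $Y$. The resulting manifold is incomplete, although it contains
$Y$.

It is also not enough that $H$ alone is reductive. The affine plane is simply
connected and has isotropy group $\GL(2,\RR)$. But the torus carries the
complete affine structure $\RR^2/\ZZ^2$ as well as the incomplete one
$(\RR^2\setminus\{0\})/(x\sim2x)$.
\end{example}

\begin{example}
In Example \ref{ex_spaceform}, let $u\neq0$ be an isotropic vector, and put
\[
U=\{x\in X\mid\langle x,u\rangle>0\}.
\]
A solvable subgroup of $G$ acts simply transitively on $U$, so it preserves a
reduction to $L$. The proofs of Lemma \ref{lem_connection} and Theorem
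\ref{thm_structure} apply to $U$, with this group in place of $Q$. Here
$U\cap Y$ is an open hemisphere. So the estimates of section
\ref{sec_structure} alone cannot exclude incomplete manifolds.
\end{example}

\section{Lifting Paths along an Expanding Distribution}
\label{sec_lifting}

The following is a standard variant of Ehresmann's fibration theorem, compare
\cite{Hermann,Rabier}. We include the proof for the convenience of the reader.

\begin{prop}\label{prop_lifting}
Let $P$ be a complete Riemannian manifold, not necessarily connected, and let
$S$ be a Riemannian manifold for which $\exp_{s_0}:T_{s_0}S\to S$ is a
diffeomorphism. Let $f:P\to S$ be a submersion, and let $\cE$ be a smooth
complement to $\ker df$ such that $\|v\|\leq|df(v)|$ for all $v\in\cE$. Then
every smooth path $\sigma:[0,1]\to S$ has a unique lift tangent to $\cE$ with
any given initial point in $f^{-1}(\sigma(0))$. The map
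\[
\Phi:f^{-1}(s_0)\times T_{s_0}S\to P,
\]
which sends $(z,\eta)$ to the end point of the lift of
$t\mapsto\exp_{s_0}(t\eta)$ starting at $z$, is a diffeomorphism.
\end{prop}
\begin{proof}
The lifts of $\sigma$ are the integral curves of a smooth vector field on the
manifold $\{(t,z)\mid f(z)=\sigma(t)\}$. So they exist locally and are unique.
A lift defined on an interval $[0,b)$ is not longer than $\sigma$. Since $P$ is
complete, it converges as $t\to b$, and it can be continued. Thus every lift is
defined on $[0,1]$.

The map $\Phi$ is smooth, by the smooth dependence of solutions of differential
equations on parameters. Given $w\in P$, put $\eta=\exp_{s_0}^{-1}(f(w))$, and
let $z$ be the end point of the lift of $t\mapsto\exp_{s_0}((1-t)\eta)$ which
starts at $w$. The map $w\mapsto(z,\eta)$ is smooth for the same reason. By the
uniqueness of lifts, it is inverse to $\Phi$.
\end{proof}

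\end{document}
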